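\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\oc}{\overline{\mathbb C}}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M^+}
\newcommand{\Pp}{\mathrm P}
\newcommand{\h}{\mathrm h}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Geometric equilibrium states]{Geometric Equilibrium States for All Rational Maps and Rational Semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the geometric potentials $-t\log|f'|$ for the skew product of an arbitrary finitely generated semigroup of rational maps. Under one inequality for the pressure, and with no condition on critical orbits or neutral cycles, the pressure is real-analytic and there is a unique equilibrium state, which is exponentially mixing. As a consequence, the geometric pressure of every rational map is real-analytic between its condensation and freezing points, so it has at most two phase transitions. We also show that the positive part of the pressure depends continuously on the map.
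\end{abstract}
\maketitle

\section{{\bf Introduction}}

Let $G=\langle f_1,\ldots,f_s\rangle$ be the semigroup generated under composition by non-constant rational maps of the sphere $\oc$. We assume that $\deg f_1\ge2$; the other generators may have degree one. The Fatou set $F(G)$ is the largest open set on which $G$ is normal, and the Julia set $J(G)$ is its complement. Each generator maps $F(G)$ into itself. By Montel's theorem, $J(G)$ lies in every closed backward invariant set with at least three points. See \cite{HM} for these facts.

For one rational map, Denker and Urba\'nski \cite{DU} proved that a H\"older potential has a unique equilibrium state when its pressure exceeds its supremum. Sumi and Urba\'nski \cite{SU} extended this to semigroups satisfying three conditions on their critical points and M\"obius elements, under the inequality $\Pp(\psi)>\sup\psi+\log s$. The geometry of Julia sets, however, is governed by the potentials $-t\log|f'|$, which are singular at the critical points. Their pressure determines the hyperbolic dimension, the Lyapunov spectrum \cite{GPR}, and the integral means spectrum of a polynomial basin of infinity \cite{BMS}. For semigroups these potentials have been treated in the expanding and semi-hyperbolic cases \cite{S,ASU}.

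Even for a single rational map $g$ of degree at least two the theory has been incomplete. Put
$$
\Pp_g(t)=\sup_\mu\big(\h_\mu(g)-t\chi_\mu\big),\qquad \chi_\mu=\int\log|g'|\,d\mu,
$$
where $\mu$ runs over the invariant probability measures on $J(g)$. Let $\chi_{\inf}$ and $\chi_{\sup}$ be the infimum and supremum of the exponents $\chi_\mu$. The inequality
$$
\Pp_g(t)>\max\{-t\chi_{\inf},-t\chi_{\sup}\}
$$
defines an interval $(t_-,t_+)$ containing $0$, whose ends are called the condensation and freezing points. On either side of it $\Pp_g$ is linear. The basic problem is whether $\Pp_g$ is analytic, with a unique equilibrium state, throughout $(t_-,t_+)$; see the survey \cite{P2}.

Ruelle \cite{R} settled the hyperbolic case, and Makarov and Smirnov \cite{MS1} settled the range $t<0$ for all maps. For $t>0$, maps with non-recurrent critical points were studied in \cite{MS2,StU}, and recently by specification in the parabolic case \cite{HT}. Dobbs \cite{D} proved general uniqueness results for measures of positive exponent. The strongest result on existence and analyticity known to us is due to Przytycki and Rivera-Letelier \cite{PRL}. It requires expansion away from the critical points and arbitrarily small nice couples. It therefore leaves out maps with Cremer points or rotation domains, and it is not known to apply to general infinitely renormalizable maps. Our purpose is to remove all such hypotheses.

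We use the round metric of curvature one, with area $A$, and $|g'|$ is the spherical derivative. For a word $u=u_1\cdots u_n$ in the letters $1,\ldots,s$, put $|u|=n$ and $f_u=f_{u_n}\circ\cdots\circ f_{u_1}$. Let $[u]$ be the corresponding cylinder in $\Sigma_s=\{1,\ldots,s\}^{\mathbb N}$, and let $\omega|n$ be the initial word of length $n$ of $\omega\in\Sigma_s$. The skew product on $\Sigma_s\times\oc$ is
$$
f(\omega,z)=(\sigma\omega,f_{\omega_1}(z)),\qquad |f'|(\omega,z)=|f'_{\omega_1}(z)|.
$$
Let $\psi(\omega,z)=\psi_{\omega_1}(z)$, where $\psi_1,\ldots,\psi_s$ are real $C^2$ functions; the main case is $\psi=0$. We write $\psi_u(z)$ for the value of $\sum_{j<|u|}\psi\circ f^j$ on $[u]\times\{z\}$.

Let $\M$ be the set of ergodic $f$-invariant probability measures with $\chi_\mu=\int\log|f'|\,d\mu>0$. These measures are carried by $\Sigma_s\times J(G)$. Define
$$
\Pp(\psi,t)=\sup_{\mu\in\M}\Big(\h_\mu(f)+\int\psi\,d\mu-t\chi_\mu\Big).
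$$
This is a finite, convex, non-increasing function of $t$. A measure in $\M$ attaining the supremum is an \emph{equilibrium state}. By subadditivity we may also define
$$
Q(\psi)=\lim_{n\to\infty}\frac1n\log\max_{z}\sum_{\substack{|u|=n\\ f_u(z)\in J(G)}}e^{\psi_u(z)},
\qquad
\chi_{\sup}=\lim_{n\to\infty}\frac1n\log\max_{|u|=n}\|f_u'\|_\infty .
$$
Clearly $Q(\psi)\le\sup\psi+\log s$. For $s=1$ we have $Q(0)=0$, and the two definitions of $\chi_{\sup}$ agree because $\log|f'|$ is upper semicontinuous.

\begin{thm}[{\bf Main result}]\label{main}
Let $G$ and $\psi$ be as above, and suppose that $t\in\R$ satisfies
\begin{equation}\label{gap}
\Pp(\psi,t)>Q(\psi)+\max\{-t,0\}\,\chi_{\sup}.
\end{equation}
Then the following hold.
\begin{enumerate}
\item The function $\Pp(\psi,\cdot)$ is real-analytic near $t$.
\item There is exactly one equilibrium state $\mu$. It is absolutely continuous with respect to a conformal probability measure with Jacobian $e^{\Pp(\psi,t)-\psi}|f'|^t$, whose projection to $\oc$ is atomless and has support $J(G)$.
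\item For every H\"older function $\Phi$ on $\Sigma_s\times\oc$ there are $C>0$ and $\theta<1$ such that, for all bounded Borel functions $\Psi$,
$$
\Big|\int\Phi\cdot\Psi\circ f^n\,d\mu-\int\Phi\,d\mu\int\Psi\,d\mu\Big|\le C\theta^n\|\Psi\|_\infty .
$$
\item Under $\mu$, the variables $(\log|(f^n)'|-n\chi_\mu)/\sqrt n$ converge in law to a centred Gaussian with variance $\partial_t^2\Pp(\psi,t)\ge0$.
\end{enumerate}
\end{thm}

For one map, Theorem~\ref{main} covers the whole interval $(t_-,t_+)$ whenever $\chi_{\inf}=0$. The remaining maps are the topological Collet--Eckmann maps, to which \cite{PRL} applies. This solves the problem stated above.

\begin{thm}\label{single}
For every rational map $g$ of degree at least two, $\Pp_g$ is real-analytic on $(t_-,t_+)$, and $-t\log|g'|$ has a unique equilibrium state for every $t$ in this interval. In particular, $\Pp_g$ fails to be analytic at no more than two points.
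\end{thm}

The dimension of the Julia set is a very discontinuous function of the map \cite{Sh}. The positive part of the pressure is not.

\begin{thm}\label{cont}
Fix the degrees of the generators. Then $\max\{\Pp(0,t),\log s\}$ is a continuous function of $(f_1,\ldots,f_s,t)$ for $t\ge0$. On the open set where $\Pp(0,t)>\log s$, the pressure is locally H\"older continuous and the equilibrium state is weakly continuous. In particular, $\max\{\Pp_g(t),0\}$ is continuous on $\mathrm{Rat}_d\times[0,\infty)$.
\end{thm}

\noindent{\bf Examples.}
\begin{itemize}
\item Let $g$ have a Cremer point or a Siegel disc. Then $\chi_{\inf}=0$. So $\Pp_g$ is analytic from $t_-$ up to its first zero and vanishes afterwards. Thus the strict inequality in \eqref{gap} is needed.
\item If the sets $f_i^{-1}(J(G))$ are pairwise disjoint, then $Q(0)=0$. Theorem~\ref{main} then applies to every $t\ge0$ with $\Pp(0,t)>0$.
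\item For every $G$ we have $\Pp(0,0)=\log\sum_i\deg f_i>\log s$ (Remark~\ref{zero}). So \eqref{gap} holds whenever $|t|$ and $\|\psi\|_\infty$ are small.
\end{itemize}

\begin{rem}\rm
Condition \eqref{gap} is a counterpart of the inequality in \cite{SU}, and we need none of the conditions (E1)--(E3) imposed there. Our $\psi$ is smooth, so we do not recover the theorem of \cite{SU} for all H\"older potentials. Nor do we say anything where equality holds in \eqref{gap}.
\end{rem}

The idea of the proof is as follows. A bump of radius $r$ and height $r^{-t}$ is sent by the Perron--Frobenius operator to another such bump, whether the map expands or contracts. We take sums of bumps of height $r^{-\tau}$, with $\tau$ slightly larger than $t$. A small bump is then multiplied by $|f'|^{\tau-t}$. This factor is at most slightly larger than one, and it vanishes at the critical points. Their recurrence therefore has no effect on the essential spectrum.

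The resulting space is an atomic form of the Besov space $B^{2-\tau}_{1,1}$ \cite{FJ}, although we do not use this identification. Atomic decompositions were applied to transfer operators of piecewise expanding maps by Arbieto and Smania \cite{AS}. Sobolev spaces were used for $t<0$ in \cite{MS1}, and a spectral gap for H\"older weights was obtained in \cite{BD}.

Sections 2 and 3 contain the estimates, Section 4 the spectral gap, and Section 5 the equilibrium states. Section 6 treats varying generators and completes the proofs. The letter $C$ denotes constants that may change from line to line.

\section{Atoms}

Fix $0<\tau<2$. Functions are complex-valued, and $\|\cdot\|_1$ is the norm of $L^1=L^1(A)$. Inequalities in $L^1$ hold almost everywhere. For $\beta\in C^{1,1}(\oc)$ put
$$
N_r(\beta)=\max_{k=0,1,2}r^k\|\nabla^k\beta\|_\infty .
$$
An \emph{atom} with centre $x$ and radius $r\in(0,4]$ is a function $a\in C^{1,1}$ that vanishes outside $B(x,r)$ and satisfies $N_r(a)\le r^{-\tau}$. Thus
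\begin{equation}\label{small}
\|a\|_1\le\pi r^{2-\tau}.
\end{equation}
Since $B(x,4)=\oc$, every function in $C^{1,1}$ is a multiple of an atom.

Let $\B\subset L^1$ consist of the sums $\vp=\sum c_ja_j$ of atoms with $\sum|c_j|<\infty$. Let $\|\vp\|$ be the infimum of $\sum|c_j|$ over all such representations. Then $\B$ is a Banach space, continuously embedded in $L^1$, and $C^{1,1}$ is dense in it. Let $\K\subset\B$ be the cone of functions having a representation with all $c_j\ge0$ and $a_j\ge0$. Let $\|\vp\|_+$ be the infimum of $\sum c_j$ over these representations.

\begin{lem}\label{space}
\begin{enumerate}
\item[(a)] We have $\|\beta\vp\|\le CN_1(\beta)\|\vp\|$. For each $\vp\in\B$ there is $\vp^*\in\K$ with $|\vp|\le\vp^*$.
\item[(b)] For every $\e>0$ there is $C_\e$ such that $\|\beta\|\le\e N_1(\beta)+C_\e\|\beta\|_1$. If $\beta\ge0$, the same bound holds for $\|\beta\|_+$. In particular, bounded subsets of $C^{1,1}$ are relatively compact in $\B$.
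\item[(c)] The unit ball of $\B$ is relatively compact in $L^1$. If $\|\vp_k\|_+\le M$ and $\vp_k\to\vp$ in $L^1$, then $\vp\in\K$ and $\|\vp\|_+\le CM$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The first claim is the Leibniz rule. For the second, bound each atom by a constant times a non-negative atom of radius $\min\{2r,4\}$.

(b) A non-negative partition of unity at scale $\delta$ cuts $\beta$ into $O(\delta^{-2})$ pieces. Each is $C\delta^\tau N_\delta(\beta)$ times an atom. Hence
$$
\|\beta\|\le C\delta^{\tau}N_1(\beta)+C\delta^{\tau-2}\|\beta\|_{C^1}.
$$
Choose $\delta$ small, and then use $\|\beta\|_{C^1}\le\e'N_1(\beta)+C_{\e'}\|\beta\|_1$ with $\e'$ small. The pieces are non-negative if $\beta$ is.

(c) Using finite nets at dyadic scales, fix a countable family of balls with the following properties. Only finitely many have radius above any given positive number. Every atom is $C$ times an atom on one of these balls.

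Convex combinations of atoms on one ball are atoms. So, losing a factor $C$, we may index all representations by this fixed family. Given a bounded sequence, pass to a diagonal subsequence along which each coefficient converges and each atom converges in $C^1$. The limits are atoms, and they are non-negative in the case of $\K$. By \eqref{small}, the terms of radius less than $r$ contribute $O(r^{2-\tau})$ in $L^1$, uniformly along the sequence. Both claims follow.
\end{proof}

Let $S_\delta\vp$ be the average of $\vp\circ\rho$ over rotations $\rho$, against a smooth probability density supported within $\delta$ of the identity. Rotations preserve the atoms of each radius, and by (b) they act continuously on $\B$. Therefore $\|S_\delta\|\le1$, and $S_\delta a$ is an average of atoms with the same radius as $a$. Also $S_\delta\vp\to\vp$ in $\B$ as $\delta\to0$, uniformly on bounded subsets of $C^{1,1}$. Finally,
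\begin{equation}\label{smooth}
N_1(S_\delta\vp)\le C_\delta\|\vp\|_1,
\end{equation}
so $S_\delta$ is a compact operator on $\B$.

\section{Distortion Estimates}

For $t\in\mathbb C$ with $\kappa:=\tau-\re t>0$, define
$$
\LL_u\vp(x)=\sum_{f_u(y)=x}e^{\psi_u(y)}|f_u'(y)|^{-t}\vp(y),\qquad
\LL=\sum_{i=1}^s\LL_i .
$$
Then $\LL^n=\sum_{|u|=n}\LL_u$. We write $\LL_{(t)}$ for $\LL$ when $t$ varies. For real $t$, a change of variables gives
\begin{equation}\label{change}
\int\LL_u\vp\,dA=\int e^{\psi_u}|f_u'|^{2-t}\vp\,dA .
\end{equation}
In particular, $\LL_u$ is bounded on $L^1$, also for complex $t$. The following estimate is the key to the paper.

\begin{lem}\label{push}
There is an absolute constant $C_0$ such that, for every word $u$ and every atom $a$ with centre $x$ and radius $r$,
$$
\|\LL_ua\|\le C_0\,e^{\psi_u(x)}|f_u'(x)|^{\kappa}+C_u\,r^{\kappa}.
$$
If $t$ is real and $a\ge0$, the same bound holds for $\|\LL_ua\|_+$. The constant $C_u$ is locally uniform in $t$ and in the generators, their degrees being fixed. The operator $\LL_u$ on $\B$ depends holomorphically on $t$.
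\end{lem}

\begin{proof}
Put $g=f_u$, $w=e^{\psi_u}|g'|^{-t}$ and $\Delta(x)=\min\{1,\dist(x,\operatorname{Crit}g)\}$. The function $|g'|$ is a positive smooth function times the product of the chordal distances to the critical points, counted with multiplicity. The smooth factor varies continuously with $g$. Hence, locally uniformly in $g$,
\begin{equation}\label{log}
|g'|\le C\Delta,\qquad \big|\nabla^k\log|g'|\big|\le C\Delta^{-k}\quad(k=1,2).
\end{equation}
Fix a small $\eta>0$, depending on these constants and on $\psi_u$ and $t$.

Suppose first that $r\le\eta\Delta(x)$. By \eqref{log}, $g$ is univalent on $B(x,2r)$. On $B(x,r)$ we have $r^k|\nabla^kw|\le2|w(x)|$ for $k=0,1,2$. The image $g(B(x,r))$ lies in the ball of radius $r'=2r|g'(x)|$ about $g(x)$. On this image the inverse branch has first derivative at most $2/|g'(x)|$ and second derivative at most $1/(r|g'(x)|^2)$. Thus $\LL_ua=(wa)\circ g^{-1}$ satisfies
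$$
N_{r'}(\LL_ua)\le C|w(x)|r^{-\tau}
$$
with an absolute constant. It follows that
\begin{equation}\label{univ}
\|\LL_ua\|\le C_0|w(x)|\,|g'(x)|^\tau=C_0e^{\psi_u(x)}|g'(x)|^\kappa .
\end{equation}

Suppose now that $r>\eta\Delta(x)$. Take a non-negative Whitney partition of unity $(\xi_j)$ on $\oc\setminus\operatorname{Crit}g$. Here $\xi_j$ is supported in $B(x_j,r_j)$, with $r_j=\eta\Delta(x_j)$ and $N_{r_j}(\xi_j)\le C$. Since the critical set is finite, each dyadic interval contains at most $C$ of the radii $r_j$.

If $\xi_ja\ne0$, then $\Delta(x_j)\le\Delta(x)+r+r_j$, so $r_j\le Cr$. Hence $\xi_ja$ is $C(r_j/r)^\tau$ times an atom on $B(x_j,r_j)$. By \eqref{univ} and \eqref{log},
$$
\|\LL_ua\|\le\sum_j\|\LL_u(\xi_ja)\|\le C\sum_{r_j\le Cr}(r_j/r)^\tau r_j^{\kappa}\le Cr^\kappa .
$$

All pieces are non-negative when $t$ is real and $a\ge0$. Each piece is holomorphic in $t$ with values in $C^{1,1}$, and the series converge in $\B$ locally uniformly in $t$. So $\LL_u$ is strongly holomorphic, and hence holomorphic in operator norm.
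\end{proof}

From now on $t$ is real unless stated otherwise. Put
$$
\overline Q=\lim_{n\to\infty}\frac1n\log\max_z\sum_{|u|=n}e^{\psi_u(z)},\qquad
\Theta=e^{\overline Q+\kappa\chi_{\sup}},
$$
and
$$
\Theta_n=\max_z\sum_{|u|=n}e^{\psi_u(z)}|f_u'(z)|^\kappa .
$$
Then $\limsup\Theta_n^{1/n}\le\Theta$. The next lemma shows that the Fatou set cannot produce faster growth.

\begin{lem}\label{fatou}
Let $\vp=\sum c_ja_j$, where $c_j\ge0$, $\sum c_j<\infty$, and the $a_j$ are non-negative atoms vanishing on $J(G)$. Then $\|\LL^n\vp\|_1=O(\Theta_n)$.
\end{lem}

\begin{proof}
Put $d(z)=\dist(z,J(G))$. Each $f_u$ maps the hyperbolic set $F(G)$ into itself. The Schwarz lemma gives $|f_u'|\le C/d$ on $F(G)$, with $C$ independent of $u$.

Let $a$ be one of the atoms, with radius $r$. Since $a\ge0$, its gradient also vanishes on $J(G)$. Therefore
$$
a\le r^{-\tau}\min\{1,(d/r)^2\}\le r^{-2}d^{\,2-\tau}.
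$$
The support of $a$ has area at most $\pi r^2$. By \eqref{change},
$$
\|\LL^na\|_1\le C\Theta_n\int_{F(G)}a\,d^{\,\tau-2}\,dA\le C\Theta_n.\qedhere
$$
\end{proof}

For $t\le2$ put
$$
Z_n(t)=\sum_{|u|=n}\int e^{\psi_u}|f_u'|^{2-t}\,dA .
$$
When $t<\tau$, this equals $\|\LL^n1\|_1$. The next lemma uses Katok's counting argument \cite{K}. It holds for arbitrary generators and weights.

\begin{lem}\label{lower}
We have $\liminf\frac1n\log Z_n(t)\ge\Pp(\psi,t)$. In particular, $\Pp(\psi,2)\le\overline Q$.
\end{lem}

\begin{proof}
Let $\nu\in\M$ have entropy $\h$ and exponent $\chi$, and let $\e>0$. The ergodic theorem and the Brin--Katok theorem \cite{BK} give $\delta>0$ and a set $Y$ with $\nu(Y)\ge1/2$ having the following property. For all large $n$ and all $(\omega,z)\in Y$,
$$
\big|\log|f'_{\omega|j}(z)|-j\chi\big|\le\e n\quad(0\le j\le n),\qquad
\Big|\psi_{\omega|n}(z)-n\int\psi\,d\nu\Big|\le\e n,
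$$
and the $(n,\delta)$-Bowen ball of $(\omega,z)$ has measure at most $e^{-n(\h-\e)}$.

In particular, the one-step derivatives along the first $n$ steps are at least $e^{-2\e n}$. Put $\rho=e^{-n(\chi+4\e)}$. The functions $|f_i'|$ are Lipschitz. Induction on $j\le n$ then shows that $f_{\omega|j}(B(z,2\rho))$ has diameter $O(e^{-3\e n})$, and that $\log|f'_{\omega|j}|$ oscillates by $O(ne^{-\e n})$ on $B(z,2\rho)$. The oscillation of $\psi_{\omega|n}$ there also tends to zero.

The set $[\omega|n]\times B(z,2\rho)$ therefore lies in a Bowen ball of order $n-O(1)$. So its measure is at most $e^{-n(\h-2\e)}$. Take a maximal disjoint family of sets $[\omega|n]\times B(z,\rho)$ with $(\omega,z)\in Y$. Their doubles cover $Y$, so there are at least $\frac12e^{n(\h-2\e)}$ of them. Each contributes at least
$$
\rho^2\exp\Big(n\Big(\int\psi\,d\nu+(2-t)\chi-C\e\Big)\Big)
$$
to $Z_n(t)$. Let $\e\to0$.
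\end{proof}

\section{Perron--Frobenius Operators and the Spectral Gap}

\begin{prop}\label{LY}
For every $\alpha>\Theta$ there are $N\ge1$ and $C$ such that
$$
\|\LL^N\vp\|\le\alpha^N\|\vp\|+C\|\vp\|_1\qquad(\vp\in\B),
$$
$$
\|\LL^N\vp\|_+\le\alpha^N\|\vp\|_++C\|\vp\|_1\qquad(\vp\in\K).
$$
The essential spectral radius of $\LL$ on $\B$ is at most $\Theta$.
\end{prop}

\begin{proof}
Choose $N$ with $4C_0\Theta_N<\alpha^N$. By Lemma~\ref{push}, there is $r_0>0$ such that $\|\LL^Na\|\le\alpha^N/2$ for every atom of radius at most $r_0$. The same holds for $\|\cdot\|_+$ if $a\ge0$. For these atoms, $\|\LL^N(a-S_\delta a)\|\le\alpha^N$ for every $\delta$.

The remaining atoms form a bounded subset of $C^{1,1}$. So the last inequality holds for them too when $\delta$ is small. Thus
$$
\|\LL^N-\LL^NS_\delta\|\le\alpha^N .
$$
The compactness of $S_\delta$ bounds the essential spectral radius, and \eqref{smooth} gives the first inequality.

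For the second, take a non-negative representation of $\vp$ with $\sum c_j\le\frac32\|\vp\|_+$. The atoms of radius at most $r_0$ contribute at most $\frac34\alpha^N\|\vp\|_+$. The other terms add up to a function $\beta$ with $0\le\beta\le\vp$ and $N_1(\beta)\le C\|\vp\|_+$. Since $\|\LL^N\beta\|_+\le C\|\beta\|_+$, Lemma~\ref{space}(b) finishes the proof.
\end{proof}

Let $R$ be the spectral radius of $\LL$ on $\B$. By Lemma~\ref{lower},
\begin{equation}\label{RP}
\log R\ge\Pp(\psi,t).
\end{equation}
For the rest of this section and in Section 5 we assume that
\begin{equation}\label{standing}
R>\Theta .
\end{equation}
Put $L=\LL/R$ and $L_u=R^{-|u|}\LL_u$. Iterating Proposition~\ref{LY} with $\alpha<R$, we find $\theta<1$ such that
\begin{equation}\label{iter}
\|L^n\vp\|_+\le C\theta^n\|\vp\|_++C\sum_{j=0}^n\theta^{n-j}\|L^j\vp\|_1\qquad(\vp\in\K).
\end{equation}

We start with the usual Krein--Rutman construction. The resolvent $\mathcal R(\lambda)=(\lambda-L)^{-1}$ is meromorphic for $|\lambda|>\Theta/R$, and it has a pole on the unit circle. For $|\lambda|>1$, the Neumann series gives $|\mathcal R(\lambda)\vp|\le\mathcal R(|\lambda|)\vp^*$. Since $\B$ embeds in $L^1$, it follows that $1$ is a pole, and that its order $q$ is maximal among the poles on the unit circle. The operator
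$$
\Pi=\lim_{\lambda\downarrow1}(\lambda-1)^q\mathcal R(\lambda)
$$
is non-zero and positive, and $L\Pi=\Pi L=\Pi$. Since $C^{1,1}$ is dense and $|\Pi\beta|\le\|\beta\|_\infty\Pi1$, the function $h=\Pi1$ is not zero. Define
$$
m(\vp)=\int\Pi\vp\,dA\Big/\int h\,dA .
$$
This is a bounded positive functional on $\B$ with $m(1)=1$ and $m\circ L=m$. On $C^{1,1}$ it is given by a probability measure, which we also call $m$.

\begin{lem}\label{support}
We have $m(B(x,r))\le Cr^\tau$ for every ball, and the support of $m$ is $J(G)$.
\end{lem}

\begin{proof}
The first claim follows by testing $m$ on atoms. Hence the support $S$ of $m$ has no isolated points.

Let $f_i(y)=x\in S$, where $x$ is not a critical value of $f_i$. If $\beta\in C^{1,1}$ is non-negative and $\beta(y)>0$, then $L\beta$ is bounded below by a positive constant near $x$. So $m(\beta)=m(L\beta)>0$, and $y\in S$. Since $f_i$ is open and $S$ is perfect, we get $f_i^{-1}(S)\subset S$. Therefore $S\supset J(G)$.

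Conversely, let $\beta\ge0$ be supported in $F(G)$. By Lemma~\ref{fatou}, $\|L^n\beta\|_1\to0$ exponentially. Hence $\Pi\beta=0$ and $m(\beta)=0$.
\end{proof}

\begin{thm}\label{spectral}
We have $h\in\K$ and $m(h)=1$. There is $\theta<1$ such that
$$
\|L^n\vp-m(\vp)h\|\le C\theta^n\|\vp\|\qquad(\vp\in\B,\ n\ge0).
$$
\end{thm}

\begin{proof}
Lemma~\ref{fatou} and \eqref{standing} give the following fact.
\begin{itemize}
\item[($*$)] If $\vp\in\K$ and $\|L^n\vp\|_1$ does not tend to zero, then $\vp\ge c>0$ on some disc meeting $J(G)$. In particular, $m(\vp)>0$.
\end{itemize}
Indeed, some atom with positive coefficient in a non-negative representation of $\vp$ must be positive at a point of $J(G)$.

\emph{Step 1: $q=1$.} For $1<\lambda<2$ put $h_\lambda=(\lambda-1)^q\mathcal R(\lambda)1$. The $L^1$ norm is additive on non-negative functions. Summing \eqref{iter} therefore gives $\|h_\lambda\|_+\le C+C\|h_\lambda\|_1$. Since $h_\lambda\to h$, Lemma~\ref{space}(c) shows that $h\in\K$. As $Lh=h$, ($*$) gives $m(h)>0$. But $m(h_\lambda)=(\lambda-1)^{q-1}$. Hence $q=1$ and $m(h)=1$.

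Thus all poles on the unit circle are simple. Let $E$ be the finite-dimensional span of the corresponding eigenvectors, and let $\Pi_E$ be the spectral projection onto $E$. The powers $L^n$ are bounded, $L^n-L^n\Pi_E$ decays exponentially, and $L^{n_k}\to\Pi_E$ for some sequence $n_k\to\infty$. In particular, $\Pi_E$ is positive and $m\circ\Pi_E=m$. It remains to prove that $\dim E=1$. Let $E_+$ be the cone of non-negative elements of $E$.

\emph{Step 2: $E_+\subset\K$.} If $\beta\in C^{1,1}$ is non-negative, then \eqref{iter} gives $\limsup\|L^n\beta\|_+\le C\|\beta\|$. By Lemma~\ref{space}(c), $\|\Pi_E\beta\|_+\le C\|\beta\|$. For $\vp\in E_+$, take $\beta=S_\delta\vp$, let $\delta\to0$, and apply that lemma again. This gives $\vp\in\K$. Since $L^{n_k}\vp\to\vp$, ($*$) applies to every non-zero $\vp\in E_+$.

\emph{Step 3: $\dim E=1$.} Otherwise there is a real non-zero $\vp\in E$ with $m(\vp)=0$. It is the difference of $\Pi_E\vp^*$ and $\Pi_E(\vp^*-\vp)$, which lie in $E_+$. The functional $m$ is strictly positive on $E_+\setminus\{0\}$. So we can choose a decomposition $\vp=\vp_1-\vp_2$ in $E_+$ for which $m(\vp_1)=m(\vp_2)$ is minimal. Both terms are non-zero. Hence $\vp_i\ge c>0$ on a disc $U_i$ meeting $J(G)$.

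By Montel's theorem, some element of $G$ maps $U_i$ onto an open set meeting $J(f_1)$. All large iterates of $f_1$ map this set over $J(f_1)$. Thus there are words $v_1,v_2$ of a common length $n$ with $f_{v_i}(U_i)\supset J(f_1)$. Choose $x\in J(f_1)$ which is a critical value of neither $f_{v_i}$. Then there is $\beta\in C^{1,1}$ with
$$
\beta(x)>0,\qquad 0\le\beta\le L^n\vp_i\quad(i=1,2).
$$
Apply $L^{n_k-n}$ and let $k\to\infty$. We obtain $\gamma\in E_+$ with $\gamma\le\vp_1$, $\gamma\le\vp_2$ and $m(\gamma)=m(\beta)>0$. The decomposition $\vp=(\vp_1-\gamma)-(\vp_2-\gamma)$ contradicts minimality.
\end{proof}

By Lemma~\ref{push} and analytic perturbation theory, for complex $t'$ near $t$ the operator $\LL_{(t')}$ has a simple dominant eigenvalue $R(t')$, holomorphic in $t'$, and a uniform spectral gap. For real $t'$, condition \eqref{standing} persists and $R(t')$ is the spectral radius.

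\section{Equilibrium States}

We keep assumption \eqref{standing}. First we define elements of $\B$ almost everywhere with respect to $m$. Lemma~\ref{support} gives $\int|a|\,dm\le C$ for all atoms. So a representation $\vp=\sum c_ja_j$ converges in $L^1(m)$. Its sum $\vp^m$ satisfies
$$
\int\beta\vp^m\,dm=m(\beta\vp)\qquad(\beta\in C^{1,1}),
$$
and hence does not depend on the representation. The map $\vp\mapsto\vp^m$ is bounded from $\B$ to $L^1(m)$.

Suppose that $\vp$ is continuous outside a finite set. If $\beta$ vanishes near that set, positivity of the functional gives $m(\beta\vp)=\int\beta\vp\,dm$. Since $m$ is atomless, $\vp^m=\vp$ almost everywhere. This applies to $\vp=L_u\beta$ with $\beta\in C^{1,1}$.

It follows that $\int L\beta\,dm=\int\beta\,dm$. So each $L_u$, given by its pointwise formula, is a contraction of $L^1(m)$. By density, $(L_u\vp)^m=L_u(\vp^m)$ for all $\vp\in\B$. We now omit the superscript.

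The formulas
$$
\int\one_{[u]}\beta\,d\tilde m=\int L_u\beta\,dm
$$
are consistent. They define a probability measure $\tilde m$ on $\Sigma_s\times\oc$ that projects to $m$. Put
$$
\tilde L\Phi(p)=R^{-1}\sum_{f(p')=p}e^{\psi(p')}|f'|(p')^{-t}\,\Phi(p').
$$
Testing on the functions $\one_{[u]}\beta$ shows that $\int\tilde L\Phi\,d\tilde m=\int\Phi\,d\tilde m$. In other words, $\tilde m$ is conformal with Jacobian $Re^{-\psi}|f'|^t$. Since $\tilde Lh=h$, the probability measure
$$
\mu=h\,\tilde m
$$
is $f$-invariant.

\begin{lem}\label{mix}
The measure $\mu$ satisfies assertion (3) of Theorem~\ref{main}. In particular, it is ergodic.
\end{lem}

\begin{proof}
First let $\Phi=\sum_{|u|=k}\one_{[u]}\beta_u$ with $\beta_u\in C^{1,1}$. Put $\vp=\sum_uL_u(\beta_uh)$. Then $m(\vp)=\int\Phi\,d\mu$ and $\|\vp\|\le C^k\max_uN_1(\beta_u)$. For $n\ge k$,
$$
\int\Phi\cdot\Psi\circ f^n\,d\mu=\int(L^{n-k}\vp)\,\Psi\,d\tilde m .
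$$
By Theorem~\ref{spectral}, the correlation is at most $C\theta^{n-k}\|\vp\|\,\|\Psi\|_\infty$.

Now let $\Phi$ be H\"older. Freeze $\omega$ on cylinders of length $k$ and mollify at scale $2^{-k}$. This gives an approximation of the above form, with uniform error exponentially small in $k$ and with $N_1(\beta_u)\le C4^k$. Take $k=\lfloor\e n\rfloor$ with $\e$ small.
\end{proof}

\begin{lem}\label{exponent}
The function $\log|f'|$ is $\mu$-integrable, and $\chi_\mu=-R'(t)/R>0$.
\end{lem}

\begin{proof}
For small complex $\zeta$ we have
\begin{equation}\label{moment}
\int|(f^n)'|^\zeta\,d\mu=R^{-n}\,m\big(\LL_{(t-\zeta)}^nh\big).
\end{equation}
Indeed, conformality gives this identity with $h$ replaced by any atom. We then sum over a non-negative representation of $h$, first for real $\zeta$ and then by dominated convergence.

Taking $n=1$, we see that $\log|f'|$ has exponential moments. The first-order perturbation formula gives $\chi_\mu=-R'(t)/R$.

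For real $t'$ near $t$, the spectral gap gives $Z_n(t')^{1/n}\to R(t')$. By H\"older's inequality, $\log Z_n$ is convex on $(-\infty,2]$. Moreover, $\limsup\frac1n\log Z_n(2)\le\overline Q$. Therefore
$$
\chi_\mu\ge\frac{\log R-\overline Q}{2-t}>0.\qedhere
$$
\end{proof}

\begin{thm}\label{equil}
Under \eqref{standing}, we have $\Pp(\psi,t)=\log R$, and $\mu$ is the unique equilibrium state.
\end{thm}

\begin{proof}
The last two lemmas show that $\mu\in\M$. Its Jacobian is
$$
J_\mu=R\,e^{-\psi}|f'|^t\,\frac{h\circ f}{h},
$$
and $J_\mu\ge1$ almost everywhere by invariance. So $\log h\circ f-\log h$ is bounded below by an integrable function. Its integral is zero. Otherwise the ergodic theorem would give $|\log h\circ f^n|\to\infty$ almost everywhere, contrary to recurrence.

As in \cite{SU}, we use the inequality $\h_\mu(f)\ge\int\log J_\mu\,d\mu$, valid for invariant measures of finite-to-one maps \cite{Pa}. It gives
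$$
\h_\mu(f)+\int\psi\,d\mu-t\chi_\mu\ge\log R .
$$
Together with \eqref{RP}, this shows that $\Pp(\psi,t)=\log R$ and that $\mu$ is an equilibrium state.

For uniqueness we use the standard tangent functional argument. Let $\nu$ be an equilibrium state, and let $\Phi=\sum_{|u|=k}\one_{[u]}\beta_u$ with real $\beta_u\in C^2$. Consider the operator
$$
\vp\mapsto\sum_{|u|=k}\LL_u(e^{\e\beta_u}\vp).
$$
It is an analytic perturbation of $\LL^k$. Its spectral radius $R_\e$ therefore satisfies
$$
\log R_\e=k\log R+\e\int\Phi\,d\mu+O(\e^2).
$$
It is also the Perron--Frobenius operator of the generators $f_u$, $|u|=k$, with weights $\psi_u+\e\beta_u$. Their skew product is $f^k$. Apply Lemma~\ref{lower} to the ergodic components of $\nu$ under $f^k$, each of which has exponent $k\chi_\nu>0$, and average. This gives
$$
\log R_\e\ge k\log R+\e\int\Phi\,d\nu
$$
for both signs of $\e$. Hence $\int\Phi\,d\nu=\int\Phi\,d\mu$. Such functions are dense among the real continuous functions, so $\nu=\mu$.
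\end{proof}

\begin{rem}\label{zero}\rm
For $\psi=0$ and $t=0$ we have $Z_n=4\pi(\sum_i\deg f_i)^n$. Since $\sum_i\deg f_i>s$, condition \eqref{standing} holds for small $\tau$. Hence $\Pp(0,0)=\log\sum_i\deg f_i$.
\end{rem}

\section{Dependence on the Generators and Proofs of the Main Results}

\begin{proof}[Proof of Theorem~\ref{cont}]
Here $\psi=0$, so $\overline Q=\log s$. Write $p=(f_1,\ldots,f_s,t)$, and denote the corresponding objects by $\LL_p$, $R(p)$, $\Pp(p)$, and so on. The function $\chi_{\sup}$ is upper semicontinuous in the generators. Lemma~\ref{lower} gives $\Pp(p)\le\log s$ for $t\ge2$, and $\Pp(p)\le\log s+(2-t)\chi_{\sup}$ for $t\le2$. So it suffices to work near a point $p_0$ with $0\le t_0<2$. Choose $\tau\in(t_0,2)$ and $\alpha>\Theta(p_0)$.

For $p$ near $p_0$, the operators $\LL_p$ are uniformly bounded on $\B$ and on $L^1$. By the uniformity in Lemma~\ref{push}, they satisfy Proposition~\ref{LY} with common constants, and $\Theta(p)<\alpha$.

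For continuous $\beta\ge0$, we have $\LL_p\beta\to\LL_{p_0}\beta$ away from the critical values as $p\to p_0$. The integrals converge by \eqref{change}, so the convergence holds in $L^1$. By density and Lemma~\ref{space}(c), $\LL_p\to\LL_{p_0}$ in the norm of operators from $\B$ to $L^1$.

These are the hypotheses of the theorem of Keller and Liverani \cite{KL}, whose conclusion is as follows. On each closed subset of $\{|\lambda|>\alpha\}$ avoiding the spectrum of $\LL_{p_0}$, the resolvents of $\LL_p$ exist and are uniformly bounded on $\B$ for $p$ near $p_0$. They converge as operators from $\B$ to $L^1$. The spectral projections around the eigenvalues of $\LL_{p_0}$ in $\{|\lambda|>\alpha\}$ keep their ranks.

Suppose that $\Pp(p_0)\le\log s$. Theorem~\ref{equil} forces $R(p_0)\le\Theta(p_0)$. Hence
$$
\limsup_{p\to p_0}\Pp(p)\le\limsup_{p\to p_0}\log R(p)\le\log\alpha .
$$
We can take $\alpha$ arbitrarily close to $s$ by taking $\tau$ close to $t_0$. This proves continuity of $\max\{\Pp,\log s\}$ at $p_0$.

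Suppose that $\Pp(p_0)>\log s$. Choose $\tau$ and $\alpha$ with $\Theta(p_0)<\alpha<R(p_0)$. For $p$ near $p_0$, condition \eqref{standing} holds, so $\Pp(p)=\log R(p)$. The estimate of Theorem~\ref{spectral} holds with uniform constants, and $\int h_p\,dA$ is bounded away from zero. Therefore
$$
R(p)=Z_{n+1}(p)/Z_n(p)+O(\theta^n)
$$
uniformly. The explicit formula for $Z_n$ gives
$$
|Z_n(p)-Z_n(p')|\le C^n\dist(p,p')^\gamma
$$
for some $\gamma>0$. Taking $n$ to be a small multiple of $\log(1/\dist(p,p'))$ proves H\"older continuity.

Finally, for a word $v$ and $\beta\in C^{1,1}$, the uniform spectral gap shows that $\int\one_{[v]}\beta\,d\mu_p$ is the uniform limit, as $n\to\infty$, of
$$
Z_{2n+|v|}(p)^{-1}\sum_{|u|=|u'|=n}\int|f'_{uvu'}|^{2-t}\,\beta\circ f_u\,dA .
$$
These expressions are continuous in $p$, so $\mu_p$ is weakly continuous. The statement about $\Pp_g$ follows from \eqref{same} below.
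\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose a smooth function $\xi\ge0$ whose zero set is $J(G)$. Replace $\psi_i$ by $\psi_i-M\,\xi\circ f_i$, where $M>0$. This changes neither $\Pp(\psi,\cdot)$ nor the equilibrium states, since every measure in $\M$ is carried by $\Sigma_s\times J(G)$.

Fix $n$ and let $M\to\infty$. The continuous functions $\sum_{|u|=n}e^{\psi_u}$, formed with the modified weights, decrease to the sum in the definition of $Q(\psi)$. By compactness, their maxima converge to its maximum. By subadditivity, the modified $\overline Q$ is then at most $Q(\psi)+\e$ for large $M$, for any given $\e>0$. So we may assume that
$$
\Pp(\psi,t)>\overline Q+\max\{-t,0\}\chi_{\sup}.
$$

Lemma~\ref{lower} forces $t<2$. Choose $\tau<2$ slightly larger than $\max\{t,0\}$. Then \eqref{RP} gives \eqref{standing}, and the same holds for all real $t'$ near $t$. By Theorem~\ref{equil}, $\Pp(\psi,t')=\log R(t')$. This proves (1).

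Theorem~\ref{equil} and Lemma~\ref{support} give (2). Here the modification of $\psi$ does not affect the Jacobian, because $\int\one_{[i]}\,\xi\circ f_i\,d\tilde m=\int\xi\,L_i1\,dm=0$. Lemma~\ref{mix} gives (3).

By the uniform spectral gap, the right side of \eqref{moment} equals
$$
\big(R(t-\zeta)/R\big)^n(1+O(\zeta))+O(\theta^n).
$$
Taking $\zeta=iy/\sqrt n$ with $y\in\R$ and applying L\'evy's continuity theorem gives (4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{single}]
Take $s=1$, $f_1=g$ and $\psi=0$. Every ergodic measure on $J(g)$ has non-negative exponent \cite{P1}. Those with exponent zero have entropy zero, by Ruelle's inequality. Hence
\begin{equation}\label{same}
\max\{\Pp_g(t),0\}=\max\{\Pp(0,t),0\}.
\end{equation}
Moreover, when $\Pp_g(t)>0$, almost every ergodic component of an equilibrium state is an equilibrium state in $\M$.

Suppose that $\chi_{\inf}=0$. Then $t\in(t_-,t_+)$ means exactly that $\Pp_g(t)>\max\{0,-t\chi_{\sup}\}$. This is \eqref{gap}, and Theorem~\ref{main} applies.

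Suppose that $\chi_{\inf}>0$. By \cite{PRLS}, this is equivalent to the topological Collet--Eckmann condition. For rational maps satisfying that condition, the Main Theorem of \cite{PRL} states that $\Pp_g$ is real-analytic on $(t_-,t_+)$ and that the equilibrium state exists and is unique there. This completes the proof.
\end{proof}

\end{document}
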